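\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}
\newtheorem*{theorem*}{Theorem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Xg}{X_{\overline{\eta}}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Ah}{\widehat{A}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Adj}{Adj}
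\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}

\title{Canonical volumes in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the canonical volumes of smooth projective $n$-folds of maximal Albanese dimension, taken over all algebraically closed fields at once, satisfy the descending chain condition. We also prove that the canonical volume is constant in every smooth projective family, in positive and in mixed characteristic. If the special fiber is of general type and maximal Albanese dimension, its $m$-th plurigenus is at most the $(m+4)$-th plurigenus of the generic fiber.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The picture in characteristic zero}

Let $X$ be a smooth projective variety of dimension $n$. Its plurigenera and its \emph{canonical volume} are
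\[ P_m(X) = h^0(X,\omega_X^m), \qquad \vol(X) = \limsup_{m\to\infty} \frac{P_m(X)}{m^n/n!}. \]
The volume is positive exactly when $X$ is of general type. The moduli theory of such varieties depends on knowing how the volume varies in a family, and which values it can take. Over the complex numbers, both questions have been answered.

\begin{theorem*}[\cite{Siu98,Siu02,Pau07}]
The plurigenera are constant in a smooth projective family of complex varieties. Hence so are the volume and the Kodaira dimension.
\end{theorem*}

A set of real numbers satisfies the \emph{descending chain condition} (DCC) if it contains no infinite strictly decreasing sequence.

\begin{theorem*}[{\cite{HM06,Tak06,Tsu06}, \cite[Theorem 1.3]{HMX14}}]
The volumes of smooth complex projective varieties of dimension $n$ satisfy the DCC.
\end{theorem*}

The second theorem is deduced from the first. One shows that varieties of general type of bounded volume are birational to the members of one family, and then takes a simultaneous resolution of singularities over each stratum of the base. The version for pairs, conjectured by Koll\'ar, is proved in \cite{HMX14}.

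\subsection{The situation in positive characteristic}

When the residue characteristic is positive, plurigenera can jump in smooth families. This happens for elliptic surfaces \cite{KU85} and for surfaces of general type \cite{Suh08}, and it can happen in all sufficiently divisible degrees \cite{Bri20}. These examples leave open whether the volume, or even the property of being of general type, is invariant. Katsura and Ueno proved the invariance of the Kodaira dimension for surfaces \cite{KU85}, and there are results for threefolds that rely on the minimal model program \cite{BBS24}. We are not aware of a published answer in arbitrary dimension.

The DCC is known for surfaces in every characteristic, even with boundary \cite{Ale94}. In higher dimension, the complex proof needs three things: a uniform bound for birational pluricanonical maps, the invariance of the volume, and resolution of singularities. For varieties of maximal Albanese dimension, generic vanishing gives access to the first of these. Y.~Zhang showed that if such a variety is of general type and its Albanese morphism is separable, then its $4$-canonical map is birational \cite{Zha14}.

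\subsection{Main results}

Our first result is the DCC for varieties of maximal Albanese dimension. There is no separability assumption, and the characteristic is allowed to vary.

\begin{thmletter}[Corollary \ref{cor:dcc_mad}]\label{intro:dcc}
Fix $n \geq 1$. The set of volumes of smooth projective $n$-folds of maximal Albanese dimension, over all algebraically closed fields, satisfies the DCC.
\end{thmletter}

More generally, we prove the DCC for the smooth projective $n$-folds whose $m$-canonical map is birational, with $m$ fixed (Theorem \ref{thm:dcc}). The proof needs no resolution of singularities in positive characteristic. It rests on a specialization result, which also settles the invariance of the volume for arbitrary smooth families. Below, $\kappa_\sigma$ denotes Nakayama's numerical dimension.

\begin{thmletter}[Theorem \ref{thm:volume}]\label{intro:volume}
Let $X$ be smooth and projective, with geometrically connected fibers, over a discrete valuation ring of residue characteristic $p>0$. Let $X_0$ and $\Xg$ be its geometric special and generic fibers. Then
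\[ \vol(X_0) = \vol(\Xg) \qquad \text{and} \qquad \kappa(\Xg) \leq \kappa(X_0) \leq \kappa_\sigma(\Xg). \]
In particular, $X_0$ is of general type if and only if $\Xg$ is.
\end{thmletter}

Thus the two Kodaira dimensions agree whenever $\kappa(\Xg) = \kappa_\sigma(\Xg)$, as the abundance conjecture predicts. By \cite{Fuj13}, this applies when $\Xg$ has characteristic zero and maximal Albanese dimension. We do not prove the invariance of intermediate Kodaira dimensions without such an input.

For varieties of general type we can say much more than that the volumes agree.

\begin{thmletter}[Corollaries \ref{cor:shift} and \ref{cor:shift_mad}]\label{intro:shift}
In the situation of Theorem \ref{intro:volume}, assume that $X_0$ is of general type. Then there is an integer $c$, depending only on $X_0$, such that
\[ P_m(\Xg) \leq P_m(X_0) \leq P_{m+c}(\Xg) \qquad \text{for all } m \geq 0. \]
If $X_0$ has maximal Albanese dimension, then one can take $c = 4$.
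\end{thmletter}

Let us describe the method and its sources. To a linear system $W$ on a function field we attach an adjoint system $\Adj(W)$, made of the forms that are traces from every alteration. This is a birational version of the spaces introduced by Blickle, Schwede and Tucker \cite{BST15}. Bhatt's vanishing theorem implies that adjoint systems lift from a special fiber, as in the lifting theorems of \cite{BMP23,TY23}. We iterate this step following Siu's induction, in the form given by P\u{a}un \cite{Pau07}. Each step is computed on one smooth alteration, so finitely many steps can be spread out to the other members of a bounded family. This replaces simultaneous resolution. The uniform constants come from applying the Fourier--Mukai transform to Frobenius pushforwards, as in \cite{Zha14,HP16}.

\subsection{Notations}

\begin{itemize}
\item A \emph{variety} is an integral projective scheme over an algebraically closed field. Except for abelian varieties and projective spaces, our varieties have a fixed dimension $n \geq 1$.
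\item The letter $k$ denotes an algebraically closed field of characteristic $p>0$, and $F$ denotes the absolute Frobenius.
\item An \emph{alteration} is a surjective, generically finite morphism from a normal variety. It may be inseparable.
\item A variety has \emph{maximal Albanese dimension} if it has a morphism to an abelian variety which is generically finite onto its image.
\item For $X$ smooth, $\kappa_\sigma(X)$ is the largest integer $\nu \geq 0$ with $\limsup_m h^0(X,\omega_X^m\otimes L)/m^\nu > 0$ for some ample $L$. It is $-\infty$ if there is no such integer \cite{Nak04}.
\item A \emph{linear system} on a variety is a non-zero finite-dimensional subspace, over the ground field, of a one-dimensional vector space over the function field. It is \emph{big} if the rational map that it defines is generically finite onto its image. We write $UW$ for the span of the products of elements of $U$ and $W$, and $U^j$ for the $j$-fold product.
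\end{itemize}

\section{Preliminaries}

\subsection{Duality and traces}\label{sec:duality}

We recall what we need from \cite{Kle80,Con00}. Let $R$ be a field or a discrete valuation ring, and let $Y$ be flat and projective over $R$, with fibers of pure dimension $n$. Its dualizing sheaf $\omega_Y$ over $R$ satisfies
\begin{equation}\label{eq:duality}
\Hom(\cF,\omega_Y) = \Hom_R(H^n(Y,\cF),R)
\end{equation}
for all coherent sheaves $\cF$. On the smooth locus it is the sheaf of relative $n$-forms, and on a normal variety it is reflexive.

If $R$ is a discrete valuation ring and $Y_0$ is the special fiber, there is a natural map $\omega_Y \to \omega_{Y_0}$. On the smooth locus it is the restriction of forms. Under \eqref{eq:duality}, composing with it amounts to reducing a functional modulo the maximal ideal.

A morphism $\pi\colon Y' \to Y$ of such schemes has a trace $\Tr\colon \pi_*\omega_{Y'} \to \omega_Y$. For $\zeta \colon \cG \to \omega_{Y'}$, the map $\Tr \circ\, \pi_*\zeta$ corresponds to the functional
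\[ H^n(Y,\pi_*\cG) \longrightarrow H^n(Y',\cG) \xrightarrow{\ \zeta\ } R. \]
Traces are compatible with composition. Where $\pi$ is finite, we have $\pi_*\omega_{Y'} = \mathcal{H}om(\pi_*\cO_{Y'},\omega_Y)$ and the trace is evaluation at $1$. Hence the trace of an alteration is non-zero, and at the generic point it depends only on the extension of function fields. For finite flat morphisms between smooth schemes over any base, the trace commutes with base change.

\subsection{The Cartier operator}

Let $T$ be a smooth variety over $k$. The trace of Frobenius is the Cartier operator $C\colon F_*\omega_T \to \omega_T$. It is surjective, and we denote its kernel by $\cB$. For a line bundle $L$, iterating and twisting gives
\[ C^e\colon F^e_*(\omega_T \otimes L^{p^e}) \longrightarrow \omega_T \otimes L. \]
We also apply $C^e$ to rational sections. It satisfies $C^e(\sigma^{p^e}u) = \sigma\, C^e(u)$.

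\begin{defn}
An ample line bundle $H$ on $T$ is \emph{sufficiently ample} if, for every nef line bundle $N$, the bundle $H \otimes N$ is globally generated and
\[ H^1(T,\cB \otimes H \otimes N) = 0, \qquad H^i(T,\omega_T \otimes H \otimes N) = 0 \quad \text{for all } i>0. \]
\end{defn}

Such bundles exist by Fujita's vanishing theorem \cite{Fuj83} and Castelnuovo--Mumford regularity. The property is preserved by tensoring with a nef line bundle. In particular, if $H$ is ample and $L$ is arbitrary, then $H^l \otimes L$ is sufficiently ample for $l \gg 0$. The next lemma is standard (compare \cite{Sch14,BST15}).

\begin{lem}\label{lem:cartier}
Let $H$ be sufficiently ample on $T$.
\begin{enumerate}
\item For every alteration $\pi\colon Z \to T$, the trace $H^0(Z,\omega_Z \otimes \pi^*H) \to H^0(T,\omega_T \otimes H)$ is surjective.
\item For every $r \geq 0$ and every non-zero $\gamma \in H^0(T,H^r)$, we have
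\[ C^f\bigl(\gamma \cdot H^0(T,\omega_T \otimes H^{p^f-r})\bigr) = H^0(T,\omega_T \otimes H) \qquad \text{for } f \gg 0. \]
\end{enumerate}
\end{lem}

\begin{proof}
Since $H^1(T,\cB \otimes H^{p^j}) = 0$ for all $j \geq 0$, the maps
\begin{equation}\label{eq:onto}
C^i\colon H^0(T,\omega_T \otimes H^{p^i}) \longrightarrow H^0(T,\omega_T \otimes H)
\end{equation}
are surjective.

The image of $\pi_*\omega_Z \to \omega_T$ is a non-zero coherent subsheaf preserved by $C$. As $T$ is regular, $\omega_T$ is simple as a Cartier module (see \cite[Section 4]{Bau25}), so this image is $\omega_T$. By Serre vanishing, the map
\[ H^0(Z,\omega_Z \otimes \pi^*H^{p^i}) \longrightarrow H^0(T,\omega_T \otimes H^{p^i}) \]
is then surjective for $i \gg 0$. Its composite with \eqref{eq:onto} factors through $H^0(Z,\omega_Z \otimes \pi^*H)$. This proves (1).

Regular $F$-finite rings are strongly $F$-regular \cite[Theorem 3.1]{HH89}. Hence for some $f_0$, the map $F^{f_0}_*(\omega_T \otimes H^{-r}) \to \omega_T$ given by $u \mapsto C^{f_0}(\gamma u)$ is surjective. After twisting by $H^{p^i}$ with $i \gg 0$, it is surjective on global sections. Composing with \eqref{eq:onto} gives (2) for $f = f_0+i$.
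\end{proof}

\subsection{Three results from the literature}

The first result is Bhatt's vanishing theorem. In equal characteristic it goes back to Hochster and Huneke \cite{HH92}. We write $Y^+$ for the absolute integral closure of an integral scheme $Y$.

\begin{thm}[{\cite{Bha20}, \cite[Corollary 3.7]{BMP23}}]\label{thm:bhatt}
Let $(V,\mathfrak m)$ be a complete discrete valuation ring of residue characteristic $p>0$. Let $Y$ be integral, flat and projective over $V$, and let $M$ be a semiample line bundle on $Y$ which is big on the generic fiber. Then
\[ H^i\bigl(R\Gamma_{\mathfrak m} R\Gamma(Y^+,M^{-1})\bigr) = 0 \qquad \text{for } i < \dim Y. \]
\end{thm}

\begin{cor}\label{cor:torsion}
In Theorem \ref{thm:bhatt}, let $\dim Y = n+1$. Then there is a finite surjective morphism $Y' \to Y$, with $Y'$ integral, such that the torsion submodule of $H^n(Y,M^{-1})$ maps to zero in $H^n(Y',M^{-1})$.
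\end{cor}

\begin{proof}
The torsion submodule of $H^n(Y^+,M^{-1})$ is the image of $H^n(R\Gamma_{\mathfrak m} R\Gamma(Y^+,M^{-1}))$, so it is zero. Now $H^n(Y^+,M^{-1})$ is the filtered colimit of the modules $H^n(Y',M^{-1})$, and the torsion submodule of $H^n(Y,M^{-1})$ is finitely generated.
\end{proof}

The second result is Fujita approximation in arbitrary characteristic.

\begin{thm}[{\cite{Tak07}, \cite[Theorem 3.3]{LM09}}]\label{thm:fujita}
Let $T$ be a smooth variety of general type and let $\varepsilon>0$. Then there is $d \geq 1$ such that $U = H^0(T,\omega_T^d)$ is non-zero and
\[ \lim_{j\to\infty} \frac{\dim U^j}{(dj)^n/n!} \geq \vol(T)-\varepsilon. \]
\end{thm}

For the third, let $A$ be an abelian variety with dual $\Ah$ and Poincar\'e bundle $\cP$. We write $\cP_\alpha$ for the line bundle on $A$ given by $\alpha \in \Ah$, and $\cP^z$ for the line bundle on $\Ah$ given by $z \in A$. A coherent sheaf $\cG$ on $A$ is $\mathrm{IT}_0$ if $H^i(A,\cG \otimes \cP_\alpha) = 0$ for all $i>0$ and all $\alpha$. Its Fourier--Mukai transform $\widehat{\cG}$ is then a vector bundle on $\Ah$ with fibers $H^0(A,\cG \otimes \cP_\alpha)$. Sheaves of finite length are $\mathrm{IT}_0$, and the transform of $k(z)$ is $\cP^z$. Mukai's equivalence has the following special case.

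\begin{thm}[{\cite[Theorem 2.2]{Muk81}}]\label{thm:mukai}
If $\cG$ and $\cG'$ are $\mathrm{IT}_0$, then $\Hom(\cG,\cG') \to \Hom(\widehat{\cG},\widehat{\cG'})$ is bijective.
\end{thm}

\section{Adjoint linear systems}

\subsection{Definition and first properties}

Let $\mathbb K$ be the function field of a variety over an algebraically closed field of any characteristic. Fix a one-dimensional $\mathbb K$-vector space $\Lambda$, an integer $q \geq 1$ and a linear system $W \subseteq \Lambda^{\otimes q}$.

\begin{defn}
A \emph{model} of $(W,q)$ is a normal variety $Z$, whose function field is a finite extension $\mathbb K'$ of $\mathbb K$, together with an invertible subsheaf $M$ of the constant sheaf $\Lambda \otimes_{\mathbb K} \mathbb K'$ such that $M^q$ is the subsheaf generated by $W$. The \emph{trace image} of the model is the image of
\[ \Tr\colon H^0(Z,\omega_Z \otimes M) \longrightarrow \Omega^n_{\mathbb K} \otimes \Lambda. \]
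\end{defn}

Models exist: trivialize $\Lambda$, adjoin $q$-th roots of a basis of $W$, and normalize the graph of the rational map defined by these roots. An alteration of a model is again a model, and its trace image is contained in the original one. Any two models are dominated by a third. Since trace images are finite-dimensional, there is a smallest one.

\begin{defn}
The \emph{adjoint system} $\Adj_q(W) \subseteq \Omega^n_{\mathbb K} \otimes \Lambda$ is the smallest trace image of a model of $(W,q)$. It may be zero. We write $\Adj = \Adj_1$.
\end{defn}

By de Jong's theorem \cite{dJ96}, $\Adj_q(W)$ is the trace image of a smooth model. If $W' \subseteq W$, then on a common model we have $M' \subseteq M$ by normality, so $\Adj_q(W') \subseteq \Adj_q(W)$.

\begin{lem}\label{lem:regular}
Let $T$ be a smooth variety with function field $\mathbb K$, and let $L$ be a line bundle on $T$ with generic fiber $\Lambda$. If $W \subseteq H^0(T,L^q)$, then the trace image of every smooth model of $(W,q)$ lies in $H^0(T,\omega_T \otimes L)$. In particular, so does $\Adj_q(W)$.
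\end{lem}

\begin{proof}
Let $(Z,M)$ be a smooth model. Let $Z'$ be the normalization of the graph of $Z \dashrightarrow T$, with projections $\mu\colon Z' \to Z$ and $\pi\colon Z' \to T$. Since $Z$ is smooth, sections of $\omega_Z \otimes M$ pull back to sections of $\omega_{Z'} \otimes \mu^*M$. We have $\mu^*M^q \subseteq \pi^*L^q$, so $\mu^*M \subseteq \pi^*L$ by normality. Now apply the trace of $\pi$.
\end{proof}

In positive characteristic, some adjoint systems can be computed exactly.

\begin{lem}\label{lem:compute}
Let $T$ be a smooth variety over $k$ and let $q = p^e$ with $e \geq 0$. Let $H$ be sufficiently ample, let $U \subseteq H^0(T,H)$ be base point free, and let $s$ be an isomorphism from the generic fiber of $H$ to $\Lambda^{\otimes q}$. Then
\[ \Adj_q(sU) = C^e\bigl(s \cdot H^0(T,\omega_T \otimes H)\bigr). \]
\end{lem}

\begin{proof}
Trivialize $\Lambda$, so that $sH$ is an invertible subsheaf of $k(T)$. Let $T'$ be the normalization of $T$ in $k(T)^{1/q}$, and let $M = (sH)^{1/q}$. Then $(T',M)$ is a model of $(sU,q)$. Taking $q$-th powers identifies $(T',M)$ with $(T,H)$, and $T' \to T$ with $F^e$. So the trace image of this model is the right-hand side. By Lemma \ref{lem:cartier}(1), every alteration of $T'$ has the same trace image.
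\end{proof}

\subsection{The main specialization statement}

\begin{setup}\label{setup}
Let $V$ be a complete discrete valuation ring with residue field $k$ and fraction field $K$. Let $\overline V$ be its integral closure in $\Kb$, which is a valuation ring with residue field $k$. Let $X$ be flat and projective over $V$, and assume that the special fiber $X_0$ is integral of dimension $n$. Then $\Xg = X_{\Kb}$ is integral, and $X$ is smooth over $V$ at the generic point $\xi$ of $X_0$. These conditions persist if we replace $V$ by its integral closure in a finite extension of $K$.
\end{setup}

Let $L$ be a line bundle on a neighborhood of $\xi$, and let $W$ be a finite-dimensional $\Kb$-vector space of rational sections of $L$ on $\Xg$. An element of $W$ is \emph{integral} if it is regular at the point $\xi$ of $X_{\overline V}$. The restrictions to $X_0$ of the integral elements form a $k$-vector space, which we denote by $\red(W)$. We have
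\begin{equation}\label{eq:red}
\dim_k \red(W) \leq \dim_{\Kb} W, \qquad \red(W)\red(W') \subseteq \red(WW').
\end{equation}
For the inequality, rescale a linear relation between integral elements so that its coefficients lie in $\overline V$ and one of them is a unit.

\begin{prop}\label{prop:key}
In Setup \ref{setup}, let $W$ be a linear system of rational sections of $L^q$ on $\Xg$, and let $U \subseteq \red(W)$ be a big linear system on $X_0$. Then
\[ \Adj_q(U) \subseteq \red\bigl(\Adj_q(W)\bigr). \]
\end{prop}

\begin{proof}
Trivialize $L$ near $\xi$. Choose integral elements $w_0,\dots,w_r \in W$ that reduce to a basis of $U$. Since $\Adj_q$ preserves inclusions, we may assume that they span $W$. Choose a model $Z$ with trace image $\Adj_q(W)$, such that $Z \to \Xg$ is a morphism and the function field of $Z$ contains a $q$-th root $v_i$ of each $w_i$. After a finite extension of $K$, all of this is defined over $K$.

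Take the closure of $Z$ in a suitable product $X \times_V \bP^r_V \times_V \bP^N_V$ and normalize it. This gives a normal integral scheme $Y$, flat and projective over $V$ with generic fiber $Z$, and morphisms
\[ \pi\colon Y \to X, \qquad (v_0:\dots:v_r)\colon Y \to \bP^r_V. \]
Let $M$ be the invertible sheaf generated by the $v_i$. It is the pullback of $\cO(1)$. The $w_i$ are units on a neighborhood of $\xi$, so over this neighborhood the $v_i$ are units and $M = \cO_Y$.

On a component of the special fiber of $Y$ that dominates $X_0$, the $v_i$ restrict to $q$-th roots of a basis of $U$. As $U$ is big, the special fiber of the image of $Y$ in $\bP^r_V$ has dimension $n$. This image is flat over $V$, so its generic fiber also has dimension $n$. Hence $M$ is big on the generic fiber.

Let $Y' \to Y$ be given by Corollary \ref{cor:torsion}. Let $Z_0$ be the normalization of a reduced component of the special fiber of $Y'$ that dominates $X_0$, and let $M_0$ be the pullback of $M$ to $Z_0$. Then $\rho\colon Z_0 \to X_0$ is an alteration, and $(Z_0,M_0)$ is a model of $(U,q)$.

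Now let $\theta \in \Adj_q(U)$. By definition, $\theta = \Tr(\zeta)$ for some $\zeta \in H^0(Z_0,\omega_{Z_0} \otimes M_0)$. Consider the functional
\[ \lambda\colon H^n(Y,M^{-1}) \longrightarrow H^n(Y',M^{-1}) \longrightarrow H^n(Z_0,M_0^{-1}) \xrightarrow{\ \zeta\ } k. \]
It kills the torsion submodule, so it factors through a finite free $V$-module. It therefore lifts to a functional $H^n(Y,M^{-1}) \to V$. By \eqref{eq:duality}, the lift is given by a section $\widetilde\zeta \in H^0(Y,\omega_Y \otimes M)$. Its trace $\Theta$ belongs to $\Adj_q(W)$, by the choice of $Z$.

It remains to see that $\Theta$ is integral and reduces to $\theta$. Consider the two composites
\[ \pi_*M^{-1} \xrightarrow{\ \widetilde\zeta\ } \pi_*\omega_Y \longrightarrow \omega_X \longrightarrow \omega_{X_0}, \]
\[ \pi_*M^{-1} \longrightarrow \rho_*M_0^{-1} \xrightarrow{\ \zeta\ } \rho_*\omega_{Z_0} \longrightarrow \omega_{X_0}. \]
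By Section \ref{sec:duality}, both correspond to the composite of $H^n(X,\pi_*M^{-1}) \to H^n(Y,M^{-1})$ with $\lambda$. So they are equal. The function $1$ is a section of $\pi_*M^{-1}$ near $\xi$. Its image in $\omega_X$ is $\Theta$, and its image under the second composite is $\theta$.
\end{proof}

\subsection{Iterated adjunction}

We now run the induction of Siu and P\u{a}un, with Proposition \ref{prop:key} in place of the Ohsawa--Takegoshi theorem.

\begin{prop}\label{prop:tower}
In Setup \ref{setup}, let $\cO(1)$ be an ample line bundle on $X$ and let $T$ be a smooth variety birational to $X_0$. Let $d \geq 1$, and let $U \subseteq H^0(T,\omega_T^d)$ be non-zero. Then there are $c \geq 1$ and a non-zero $h_0 \in H^0(X_0,\cO(c))$ with the following property. The spaces defined by
\[ W_0 = H^0(\Xg,\cO(c)), \qquad W_{i+1} = \Adj(W_i) \]
are non-zero, and $h_0U^j \subseteq \red(W_{dj})$ for all $j \geq 0$.
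\end{prop}

\begin{proof}
Choose a divisor $B$ on $T$ such that $H_i = \omega_T^i(B)$ is sufficiently ample for $0 \leq i \leq d$. The space $H^0(T,H_0)$ is a finite-dimensional subspace of $k(T) = k(X_0)$. Clearing denominators, we find $c \geq 1$ and a non-zero $\varphi \in H^0(X_0,\cO(c))$ with
\[ \varphi \cdot H^0(T,H_0) \subseteq H^0(X_0,\cO(c)). \]
We may take $c$ so large that $H^0(X,\cO(c)) \to H^0(X_0,\cO(c))$ is surjective.

We claim that for all $j \geq 0$ and $0 \leq i \leq d$, and every product $\sigma$ of $j$ non-zero elements of $U$,
\begin{equation}\label{eq:tower}
\varphi\sigma \cdot H^0(T,H_i) \subseteq \red(W_{dj+i}).
\end{equation}
This holds for $(j,i) = (0,0)$ by the choice of $c$. Suppose that it holds for $(j,i)$ with $i<d$. The left-hand side of \eqref{eq:tower} is big, so Lemma \ref{lem:compute} with $e=0$ and Proposition \ref{prop:key} give
\[ \varphi\sigma \cdot H^0(T,H_{i+1}) = \Adj\bigl(\varphi\sigma \cdot H^0(T,H_i)\bigr) \subseteq \red(W_{dj+i+1}). \]
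This is the case $(j,i+1)$. The case $(j,d)$ implies the case $(j+1,0)$, because $U \cdot H^0(T,H_0) \subseteq H^0(T,H_d)$. This proves the claim. Any non-zero $h_0 \in \varphi \cdot H^0(T,H_0)$ now has the required property.
\end{proof}

\section{Smooth families}

In this section, $X$ is smooth and projective, with geometrically connected fibers, over a discrete valuation ring $V$ of residue characteristic $p$. The invariants that we compare do not change under extension of the ground field. So we extend $V$ and assume that we are in Setup \ref{setup}. By upper semicontinuity,
\begin{equation}\label{eq:usc}
P_m(\Xg) \leq P_m(X_0) \qquad \text{for all } m \geq 0.
\end{equation}

\subsection{Invariance of the volume}

\begin{lem}\label{lem:poles}
Let $d \geq 1$ and let $U \subseteq H^0(X_0,\omega_{X_0}^d)$ be non-zero. Then there is an effective ample divisor $D$ on $\Xg$ such that
\[ U^j \subseteq \red H^0\bigl(\Xg,\omega^{dj}(D)\bigr) \qquad \text{for all } j \geq 0. \]
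\end{lem}

\begin{proof}
Apply Proposition \ref{prop:tower} with $T = X_0$. Since $\Xg$ is smooth, Lemma \ref{lem:regular} shows by induction that $W_i \subseteq H^0(\Xg,\omega^i \otimes \cO(c))$. Let $h \in W_0$ be an integral element that reduces to $h_0$, and let $D$ be its divisor. Then $h$ generates $\cO(c)$ at $\xi$, and dividing by $h$ gives the result.
\end{proof}

\begin{thm}\label{thm:volume}
We have $\vol(X_0) = \vol(\Xg)$ and $\kappa(\Xg) \leq \kappa(X_0) \leq \kappa_\sigma(\Xg)$.
\end{thm}

\begin{proof}
By \eqref{eq:usc}, we have $\vol(\Xg) \leq \vol(X_0)$ and $\kappa(\Xg) \leq \kappa(X_0)$. We may thus assume that $\kappa(X_0) \geq 0$. If $U = H^0(X_0,\omega_{X_0}^d)$ is non-zero, then Lemma \ref{lem:poles} and \eqref{eq:red} give
\[ \dim U^j \leq h^0\bigl(\Xg,\omega^{dj}(D)\bigr) \leq P_{dj}(\Xg) + O(j^{n-1}). \]
For suitable $d$, the left-hand side grows like a positive multiple of $j^{\kappa(X_0)}$. Hence $\kappa(X_0) \leq \kappa_\sigma(\Xg)$. If $\vol(X_0)>0$, we choose $d$ as in Theorem \ref{thm:fujita} and obtain $\vol(\Xg) \geq \vol(X_0)-\varepsilon$, for every $\varepsilon>0$.
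\end{proof}

\begin{rem}
Any specialization of points in a Noetherian scheme is realized by a discrete valuation ring. Together with Siu's theorem, Theorem \ref{thm:volume} therefore shows that the volume is constant in a smooth projective family over any connected Noetherian base.
\end{rem}

\subsection{Lifting stable forms}

Since plurigenera can jump, the poles along $D$ in Lemma \ref{lem:poles} cannot always be removed. We now find forms that lift without poles.

\begin{defn}
Let $T$ be a smooth variety over $k$ and let $m \geq 2$. A form $\theta \in H^0(T,\omega_T^m)$ is \emph{stable} if it is a sum of forms $C^e(su)$, where $e \geq 0$, the line bundle $H$ is sufficiently ample, and
\[ s \in H^0\bigl(T,\omega_T^{p^e(m-1)} \otimes H^{-1}\bigr), \qquad u \in H^0(T,\omega_T \otimes H). \]
Here $e$ and $H$ may depend on the summand.
\end{defn}

Stable forms lie in Schwede's space $S^0(T,\omega_T^m)$ from \cite{Sch14}. Since $\sigma\, C^e(su) = C^e(\sigma^{p^e}su)$, the product of a stable form and any pluricanonical form $\sigma$ is stable.

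\begin{thm}\label{thm:stable}
Every stable form in $H^0(X_0,\omega_{X_0}^m)$ is the restriction of a section of $\omega_X^m$.
\end{thm}

\begin{proof}
It is enough to treat $\theta = C^e(su)$ with $s \neq 0$. Set $d = p^e(m-1)$, $E = H^0(X_0,H)$ and $U = sE \subseteq H^0(X_0,\omega_{X_0}^d)$. Let $D$ be given by Lemma \ref{lem:poles}.

We first find a form whose lift vanishes along $D$. Choose integral lifts to $H^0(\Xg,\omega^{dr}(D))$ of a basis of $U^r$. Since $E$ is big, their number grows like a positive multiple of $r^n$. On the other hand, the subspace $H^0(\Xg,\omega^{dr}(-D))$ has codimension $O(r^{n-1})$. So for some $r$, a non-trivial linear combination of these lifts lies in this subspace. Rescale it so that its coefficients lie in $\overline V$ and one of them is a unit. Reducing it, we find a non-zero $\gamma \in E^r$ with
\[ s^r\gamma \in \red H^0\bigl(\Xg,\omega^{dr}(-D)\bigr). \]

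Take $f \gg 0$, and set $j = p^f-r$ and $q = p^{e+f}$. Then $d(j+r) = q(m-1)$. Multiplying by $U^j$ and using \eqref{eq:red}, we obtain
\[ s^{p^f}\gamma E^j \subseteq \red(W), \qquad \text{where } W = H^0\bigl(\Xg,\omega^{q(m-1)}\bigr). \]
The bundle $H^j$ is sufficiently ample and $E^j$ is base point free. By Lemmas \ref{lem:compute} and \ref{lem:cartier}(2),
\begin{align*}
\Adj_q\bigl(s^{p^f}\gamma E^j\bigr) &= C^{e+f}\bigl(s^{p^f}\gamma \cdot H^0(X_0,\omega_{X_0} \otimes H^j)\bigr) \\
&= C^e\bigl(s \cdot H^0(X_0,\omega_{X_0} \otimes H)\bigr).
\end{align*}
This space contains $\theta$. By Proposition \ref{prop:key} and Lemma \ref{lem:regular},
\[ \theta \in \red\bigl(\Adj_q(W)\bigr) \subseteq \red H^0(\Xg,\omega^m). \]

An integral lift of $\theta$ is defined over a finite extension $V'$ of $V$. It is a section of $\omega^m$ on all of $X_{V'}$, because this scheme is normal. Since $H^0(X_{V'},\omega^m) = H^0(X,\omega_X^m) \otimes_V V'$ and $V'$ has residue field $k$, the form $\theta$ also lifts to $X$.
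\end{proof}

\begin{cor}\label{cor:shift}
If $X_0$ has a non-zero stable form of degree $c$, then $P_m(X_0) \leq P_{m+c}(\Xg)$ for all $m \geq 0$. Such a form exists for some $c$ whenever $X_0$ is of general type.
\end{cor}

\begin{proof}
Let $\theta$ be such a form. The space $\theta \cdot H^0(X_0,\omega_{X_0}^m)$ consists of stable forms, so Theorem \ref{thm:stable} and \eqref{eq:red} give the inequality. Now suppose that $X_0$ is of general type. Choose a sufficiently ample $H$ and a non-zero $u \in H^0(X_0,\omega_{X_0} \otimes H)$. For $c \gg 0$ there is a non-zero section $s$ of $\omega_{X_0}^{c-1} \otimes H^{-1}$, and $su$ is stable.
\end{proof}

\section{Varieties of maximal Albanese dimension}

\subsection{Stable forms of small degree}

The proof of the next result combines the Frobenius pushforwards of \cite{Zha14,HP16} with the continuous global generation of Pareschi and Popa \cite{PP03}. We only need constants that do not depend on the variety, and we do not try to make them optimal.

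\begin{prop}\label{prop:mad}
Let $T$ be a smooth variety over $k$, of general type and maximal Albanese dimension. Then $T$ has a non-zero stable form of degree $4$, and the $6$-canonical map of $T$ is birational onto its image.
\end{prop}

\begin{proof}
Let $a\colon T \to A$ be a morphism to an abelian variety which is generically finite onto its image. Choose a sufficiently ample $H$. Since $\omega_T$ is big, for some $q = p^e$ there is a non-zero $s \in H^0(T,\omega_T^q \otimes H^{-1})$. The map
\[ F^e_*(\omega_T \otimes H) \longrightarrow \omega_T^2, \qquad u \longmapsto C^e(su) \]
is surjective wherever $s$ does not vanish. Set $\cG = a_*F^e_*(\omega_T \otimes H)$.

The twists of $\omega_T \otimes H$ by pullbacks of ample line bundles on $A$ have no higher cohomology, so $R^ia_*(\omega_T \otimes H) = 0$ for $i>0$. Hence
\[ H^i(A,\cG \otimes \cP_\alpha) = H^i(T,\omega_T \otimes H \otimes a^*\cP_\alpha^q) = 0 \]
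for all $i>0$ and $\alpha \in \Ah$. In other words, $\cG$ is $\mathrm{IT}_0$. Let $E_\alpha$ be the image of $H^0(A,\cG \otimes \cP_\alpha)$ in $H^0(T,\omega_T^2 \otimes a^*\cP_\alpha)$.

Let $T^\circ$ be the dense open set of points $x$ such that $s(x) \neq 0$ and $a$ is finite over a neighborhood of $a(x)$. Let $\Sigma \subseteq T^\circ$ be a finite subscheme, and trivialize $\omega_T$ along $\Sigma$. Then the map $\cG \to a_*\cO_\Sigma$ is surjective. Its transform is a map of vector bundles
\[ \mathrm{ev}\colon \widehat{\cG} \longrightarrow \cE_\Sigma. \]
The fiber of $\cE_\Sigma$ at $\alpha$ is $H^0(\Sigma,a^*\cP_\alpha)$, and the image of $\mathrm{ev}$ in this fiber is $E_\alpha|_\Sigma$.

First take $\Sigma$ to be a point $x$. By Theorem \ref{thm:mukai}, $\mathrm{ev} \neq 0$. So for general $\alpha$, some element of $E_\alpha$ does not vanish at $x$. In particular, for general $\alpha$ there are non-zero elements $C^e(su) \in E_\alpha$ and $\tau \in E_{-\alpha}$. Their product $C^e(\tau^qsu)$ is a non-zero form of degree $4$. It is stable, because $H \otimes a^*\cP_\alpha^q$ is sufficiently ample.

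Now let $\Sigma$ have length two, with an exact sequence $0 \to k(y) \to \cO_\Sigma \to k(x) \to 0$. We claim that $H^0(T,\omega_T^6) \to H^0(\cO_\Sigma)$ is surjective. Granting this for all $\Sigma$, the $6$-canonical map is injective and unramified on $T^\circ$, hence birational onto its image.

By the case of a point, there is a dense open set $\Omega \subseteq \Ah$ over which $\mathrm{ev}$ has constant rank and $E_\alpha|_\Sigma$ contains a generator of the $\cO_\Sigma$-module $a^*\cP_\alpha|_\Sigma$. Given $\alpha \in \Omega$, a general $\beta$ satisfies $\beta \in \Omega$ and $-\alpha-\beta \in \Omega$. Moreover,
\[ E_\alpha E_\beta E_{-\alpha-\beta} \subseteq H^0(T,\omega_T^6). \]
Suppose that the claim fails. Then the image of $H^0(T,\omega_T^6)$ is a line $\ell$ spanned by a unit. For each $\alpha \in \Omega$, the space $I_\alpha = E_\alpha|_\Sigma$ is then a line spanned by a generator, and
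\[ I_\alpha = \ell \cdot I_\beta^{-1} \cdot I_{-\alpha-\beta}^{-1} \]
whenever $\alpha$, $\beta$ and $-\alpha-\beta$ lie in $\Omega$. For fixed $\beta \in \Omega$, the right-hand side defines a line subbundle of $\cE_\Sigma$ over the open set $-\beta-\Omega$. These open sets cover $\Ah$. So the lines $I_\alpha$ extend to a line subbundle $\cI \subseteq \cE_\Sigma$ on all of $\Ah$, each of whose fibers is spanned by a generator.

It follows that $\cI$ maps isomorphically onto the quotient $\cP^{a(x)}$ of $\cE_\Sigma$. Hence $\cE_\Sigma/\cI \cong \cP^{a(y)}$. By Theorem \ref{thm:mukai}, the projection $\cE_\Sigma \to \cE_\Sigma/\cI$ is the transform of a non-zero map $a_*\cO_\Sigma \to k(a(y))$. The composite
\[ \cG \longrightarrow a_*\cO_\Sigma \longrightarrow k(a(y)) \]
is non-zero, because the first map is surjective. But its transform vanishes over $\Omega$, and so is zero. This contradicts Theorem \ref{thm:mukai}.
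\end{proof}

Combining this with Corollary \ref{cor:shift} and \eqref{eq:usc}, we obtain the last part of Theorem \ref{intro:shift}.

\begin{cor}\label{cor:shift_mad}
Let $X$ be as in Theorem \ref{intro:volume}, with $X_0$ of general type and maximal Albanese dimension. Then $P_m(\Xg) \leq P_m(X_0) \leq P_{m+4}(\Xg)$ for all $m \geq 0$.
\end{cor}

\subsection{The descending chain condition}

\begin{thm}\label{thm:dcc}
Fix $n,m \geq 1$. Consider the smooth projective $n$-folds, over all algebraically closed fields, whose $m$-canonical map is birational onto its image. Their volumes satisfy the DCC.
\end{thm}

\begin{proof}
Suppose that $T_1,T_2,\dots$ are such varieties, over fields $k_1,k_2,\dots$, and that
\[ \vol(T_1) > \vol(T_2) > \cdots. \]
The statement is known in characteristic zero \cite[Theorem 1.3]{HMX14}, so we may assume that every $k_\nu$ has positive characteristic. We will lift forms from $T_1$ to the generic member of a family, and then specialize them to $T_\nu$ for large $\nu$.

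\smallskip
\emph{Step 1: a bounded family.} The variety $T_\nu$ is not rational. So a general projection of its $m$-canonical image is a hypersurface $Y_\nu \subseteq \bP^{n+1}_{k_\nu}$ birational to $T_\nu$. This identifies the generic fiber of $\cO_{Y_\nu}(1)$ with that of $\omega_{T_\nu}^m$, in such a way that
\begin{equation}\label{eq:hyp}
H^0(Y_\nu,\cO(c)) \subseteq H^0(T_\nu,\omega_{T_\nu}^{mc}) \qquad \text{for all } c \geq 0.
\end{equation}
Thus $\deg Y_\nu \leq m^n\vol(T_1)$, and we may assume that the degree is independent of $\nu$.

Let $t_\nu$ be the image of $[Y_\nu]$ in the projective space over $\bZ$ that parametrizes hypersurfaces of this degree. Let $S$ be minimal among the closed subsets that contain $t_\nu$ for infinitely many $\nu$, and give it the reduced structure. Then $S$ is irreducible. Discard the indices with $t_\nu \notin S$ and renumber. By minimality, every dense open subset of $S$ contains $t_\nu$ for all $\nu \gg 0$.

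There are a complete discrete valuation ring $V$, with algebraically closed residue field $k \supseteq k_1$, and a morphism $\Spec V \to S$ that sends the generic point to the generic point and restricts to $[Y_1]$ on $\Spec k$. To construct them, dominate $\cO_{S,t_1}$ by a discrete valuation ring, enlarge the residue field and complete. If $t_1$ is already the generic point, take $V = k_1[[t]]$. The corresponding hypersurface $X \subseteq \bP^{n+1}_V$ is as in Setup \ref{setup}, and $T = (T_1)_k$ is birational to $X_0$.

\smallskip
\emph{Step 2: lifting from $T_1$.} Fix a real number $v$ with $\vol(T_2) < v < \vol(T_1)$. By Theorem \ref{thm:fujita}, there is $d$ such that $U = H^0(T,\omega_T^d)$ satisfies
\begin{equation}\label{eq:growth}
\lim_{l\to\infty} \frac{\dim U^l}{(dl)^n/n!} \geq v.
\end{equation}
Let $c$, $h_0$ and $W_0,W_1,\dots$ be given by Proposition \ref{prop:tower}. Since $c$ does not depend on $j$, we can fix $j$ so large that
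\begin{equation}\label{eq:choice}
\Bigl(\frac{dj}{dj+mc}\Bigr)^n v > \vol(T_2).
\end{equation}
Let $Q$ be the closure of the image of $\Xg$ under the rational map defined by $W_{dj}$, and let $\chi$ be its Hilbert polynomial. By \eqref{eq:red},
\begin{equation}\label{eq:hilbert}
\chi(l) = \dim (W_{dj})^l \geq \dim U^{jl} \qquad \text{for } l \gg 0.
\end{equation}

\smallskip
\emph{Step 3: spreading out.} For $0 \leq i \leq dj$, fix a basis of $W_i$. It consists of rational sections of $\omega^i \otimes \cO(c)$. For $i<dj$, fix a smooth model $(Z_i,M_i)$ of $(W_i,1)$ with trace image $W_{i+1}$, such that $Z_i \to \Xg$ is a morphism.

These finitely many data are defined over a finitely generated subring $R \subseteq \Kb$ that contains the coordinate ring of a dense affine open subset of $S$. Let $X_R$ be the corresponding hypersurface over $R$. After enlarging $R$, there is an open subset $X^\circ \subseteq X_R$, smooth over $R$ and dense in every fiber, such that the following hold.
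\begin{enumerate}
\item The chosen basis of $W_i$ consists of sections of $\omega^i \otimes \cO(c)$ on $X^\circ$, and they generate this sheaf there.
\item Each $Z_i$ is smooth and projective over $R$, with geometrically connected fibers. It is finite, flat and surjective over $X^\circ$.
\item Over $X^\circ$, the line bundle $M_i$ is identified with the pullback of $\omega^i \otimes \cO(c)$. The basis of $W_i$ extends to sections that generate $M_i$ on all of $Z_i$.
\item Each basis element of $W_{i+1}$ is, over $X^\circ$, the trace of a global section of $\omega_{Z_i/R} \otimes M_i$.
\item The scheme $Q$ is flat over $R$ with geometrically integral fibers, and $X^\circ \to Q$ is dominant on every fiber.
\end{enumerate}

\smallskip
\emph{Step 4: specializing to $T_\nu$.} The morphism $\Spec R \to S$ is dominant and of finite type, so its image contains a dense open set. Hence for some $\nu \geq 2$, the point $[Y_\nu] \in S(k_\nu)$ lifts to a $k_\nu$-point of $\Spec R$. The fiber of $X_R$ at this point is $Y_\nu$. Let $W_{i,\nu}$ be the linear system on $Y_\nu$ spanned by the specialized basis of $W_i$.

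By (2) and (3), the fiber of $(Z_i,M_i)$ is a smooth model of $(W_{i,\nu},1)$. By (4) and the compatibility of the trace with base change, its trace image contains $W_{i+1,\nu}$. Starting from \eqref{eq:hyp} and applying Lemma \ref{lem:regular} on $T_\nu$ at each step, we get
\[ W_{i,\nu} \subseteq H^0\bigl(T_\nu,\omega_{T_\nu}^{i+mc}\bigr) \qquad \text{for } 0 \leq i \leq dj. \]
By (5), the image of the map defined by $W_{dj,\nu}$ has Hilbert polynomial $\chi$. So for $l \gg 0$, the inequality \eqref{eq:hilbert} gives
\[ P_{l(dj+mc)}(T_\nu) \geq \dim (W_{dj,\nu})^l = \chi(l) \geq \dim U^{jl}. \]
Letting $l$ tend to infinity and using \eqref{eq:growth} and \eqref{eq:choice}, we conclude that
\[ \vol(T_\nu) \geq \Bigl(\frac{dj}{dj+mc}\Bigr)^n v > \vol(T_2). \]
This is impossible, since $\nu \geq 2$.
\end{proof}

\begin{cor}\label{cor:dcc_mad}
The volumes of smooth projective $n$-folds of maximal Albanese dimension, over all algebraically closed fields, satisfy the DCC.
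\end{cor}

\begin{proof}
A finite union of sets that satisfy the DCC again satisfies it. Varieties that are not of general type have volume zero, and those in characteristic zero are covered by \cite[Theorem 1.3]{HMX14}. For the remaining ones, Proposition \ref{prop:mad} allows us to apply Theorem \ref{thm:dcc} with $m = 6$.
\end{proof}

\begin{rem}
In characteristic zero, the volumes of smooth $n$-folds even form a discrete set. Our argument does not rule out a bounded increasing sequence of volumes. The reason is that the open subset of $S$ found in Step 3 depends on how closely $v$ approximates $\vol(T_1)$.
\end{rem}

\end{document}
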